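\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{ThmIntro}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Constr}[Thm]{Construction}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\IA}{\mathbb A}
\newcommand{\IP}{\mathbb P}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Galois groups of quasi-ordinary surfaces]{The Galois groups of quasi-ordinary surface singularities in positive characteristic}
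\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, the Galois groups of quasi-ordinary surface singularities are the abelian groups on two generators. We determine them in every characteristic $p>0$, which solves Abhyankar's local problem for a node. A finite group occurs if and only if it carries a certain chain of commuting pairs and flags of $p$-subgroups. In particular, the answer is independent of the algebraically closed ground field and is decided by an algorithm.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field. A finite map from a normal surface germ onto $\Spec k[[x,y]]$ is a \emph{quasi-ordinary projection} if it is \'etale over
$$\cU:=\Spec k[[x,y]][1/xy].$$
The Galois groups of such projections are the finite quotients of $\pi_1(\cU)$. In characteristic zero they are the abelian groups on two generators. This is the Abhyankar--Jung theorem for surfaces \cite{J}, \cite{Ab1}. It underlies Jung's method of resolution and the characteristic exponents, which Mourtada and Schober \cite{MS1} recover from the equation by means of polyhedra.

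From now on $k$ has characteristic $p>0$. Abhyankar \cite{Ab1} discovered that the Galois group then need not even be solvable. One response is to change the class of singularities, and this leads to the Teissier singularities of \cite{MS2}. Here we keep the class and ask what replaces the Abhyankar--Jung theorem: \emph{which finite groups are quotients of $\pi_1(\cU)$?}

Write $p(G)$ for the subgroup generated by the $p$-elements of $G$. Abhyankar conjectured that $G$ occurs whenever $G/p(G)$ is abelian on two generators (see \cite{Ab2}). The analogous statement for affine curves is the theorem of Raynaud \cite{R} and Harbater \cite{H1}, and the one for a smooth branch locus was proved by Harbater and Stevenson \cite{HS}. For the node, Harbater and van der Put \cite{HP} disproved the conjecture by showing that $p(G)$ must have an abelian supplement. To our knowledge, no necessary and sufficient condition has been given since; see \cite{HOPS} for a survey.

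Let us describe our condition (the precise version is Construction \ref{constr}). A monomial valuation of irrational slope determines two commuting elements of $G$, the tame monodromies around the axes, and a flag of $p$-subgroups, the ramification filtration. We give each layer of the flag a sign, which tells in which direction its ramification grows. Such a datum is a \emph{state}. When the slope crosses a rational number, the state changes by a \emph{junction}, which is subject to four group-theoretic rules. A sequence of junctions is an \emph{admissible chain} if its two ends generate $G$ in a suitable sense. Our main result is

\begin{ThmIntro}\label{main}
For a finite group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is the Galois group of a quasi-ordinary projection of surfaces over $k$.
\item $G$ is a quotient of the fundamental group of $\Gm$ over $k((x))$.
\item $G$ has an admissible chain.
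\end{enumerate}
Condition \textup{(3)} depends only on $G$ and $p$, and there is an algorithm which decides it.
\end{ThmIntro}

Example \ref{ex} shows that it is not enough to look at the ends of the chain.

The key ingredient for sufficiency is Theorem \ref{absorb}. It says that a covering of the boundary of a disc can be extended to the disc if one accepts an error in a $p$-subgroup $P$, provided that its group normalizes $P$ and lies in the subnormal closure of $P$. (Combined with Harbater's theorem on enlarging inertia groups \cite{H2}, it contains Abhyankar's inertia conjecture for the affine line.) Its proof uses reduction of coverings from characteristic zero, an idea of Raynaud \cite{R}, together with a change of the absolute value on the ground field. It does not use the classification of finite simple groups. The patching techniques come from \cite{R}, \cite{H1}, \cite{Po}. The convexity arguments follow the theory of $p$-adic differential equations \cite{Ke}.

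The paper is organized as follows. Section 1 passes from $\cU$ to non-archimedean annuli, and Section 2 treats ramification radii. In Section 3 we define admissible chains and prove that they are necessary. Sections 4 and 5 provide the tools for constructing coverings. In Section 6 we build a covering from a chain.

\medskip

\noindent\textbf{Notation.} A $p'$-element is one of order prime to $p$. For $P\subset G$, let $\sn(P)=\sn_G(P)$ be the smallest subnormal subgroup containing $P$. It is also the largest subgroup $Q\supset P$ which is generated by the $Q$-conjugates of $P$, and it is normalized by $N_G(P)$. We fix compatible roots of unity in $k$, denote by $n$ the prime-to-$p$ part of $|G|$, and put $\Lambda=(\IZ/n)^2$.

\section{Quasi-ordinary projections and annuli}

Torsors need not be connected. The \emph{monodromy group} of a torsor is the stabilizer of a connected component. For $H\subset G$ we identify an $H$-torsor with the induced $G$-torsor. Analytic spaces are those of Berkovich, and $\cH(\xi)$ is the completed residue field of a point $\xi$.

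A \emph{base field} is a complete valued field $K\supset k$ with residue field $k$ and value group of rational rank one, which has no finite extension of degree divisible by $p$. Finite extensions of base fields are base fields. The main example is $\widehat K_0$, where $K_0\subset\overline{k((x))}$ is the fixed field of a complement to the wild inertia group. Its value group is $|x|^{\IZ[1/p]}$.

A \emph{domain} over $K$ is a closed disc minus finitely many open discs with disjoint closures, its \emph{holes}. A hole may be a disc over a finite extension of $K$. Unless stated otherwise, all radii are irrational, that is, all boundary points are of type 3. Two adjacent domains then meet in a single point $\xi$, which is an affinoid domain. Hence torsors on them are glued by an isomorphism over the field $\cH(\xi)$.

A \emph{frame} is a homomorphism $\rho:\Lambda\to G$, in other words a pair of commuting $p'$-elements. It defines a \emph{Kummer torsor}, the push-out of $(x^{1/n},y^{1/n})$. Suppose that $K$ is $k((x))$, or a base field with value group $|x|^{\IZ[1/p]}$. Let $\xi$ be the point $|y|=r$ with $r$ irrational. The tame closure of $\cH(\xi)$ is generated by roots of $x$ and $y$. By Schur--Zassenhaus, a decomposition group at $\xi$ therefore has the form $P\rho(\Lambda)$, where $P$ is the wild inertia group and the torsor modulo $P$ is the Kummer torsor of $\rho$.

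\begin{Lem}\label{annulus}
A connected $G$-torsor on $\cU$ remains connected on some closed annulus in $\{0<|y|<1\}$ over $k((x))$. Moreover, \textup{(2)} implies \textup{(1)} in Theorem \ref{main}.
\end{Lem}

\begin{proof}
The normalization of $k[[x,y]]$ in the torsor is a normal domain. Its generic fibre is thus a connected normal curve \cite[Lemma 7.3.5]{dJ}. So the torsor is connected on the punctured disc, and hence on a large annulus. A connected torsor on $\Gm$ is connected on $\{0<|y|<|x|^{-N}\}$ for large $N$, so its pull-back to $\cU$ by $y\mapsto y/x^N$ is connected.
\end{proof}

We need two theorems of Wielandt on subnormal subgroups $M,M'$ of a finite group $W$ (see \cite{W}). The join $\gen{M,M'}$ is subnormal, and its nilpotent residual is the product of the nilpotent residuals of $M$ and $M'$.

\begin{Lem}\label{join}
Let $N$ be the normal closure of $\gen{M,M'}$ in $W$. If $W=N\cdot N_W(M)=N\cdot N_W(M')$, then $N=\gen{M,M'}$.
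\end{Lem}

\begin{proof}
The join is subnormal in $N$, and by hypothesis its $N$-conjugates generate $N$.
\end{proof}

\section{Ramification radii}

In this section $C$ is a complete algebraically closed valued field with residue field $k$, of characteristic $0$ or $p$. Let $Y\to X$ be a $G$-torsor on an affinoid in $\IA^1_C$, or an algebraic $G$-torsor on a Zariski open subset, and let $t$ be the coordinate. We say that one point is \emph{below} another if its disc is contained in the disc of the other.

Let $\xi\in X$ be of type 2 or 3 and of radius $r=r(\xi)$. Let $\eta$ be a preimage, with decomposition group $D_\eta$ and wild inertia group $I_\eta$. Extend scalars so that $\eta$ gives a rational point. The \emph{generic disc} is the open disc of radius $r$ around $t(\eta)$. The component of its preimage through $\eta$ is a disc with stabilizer $I_\eta$. For $\varrho\le r$, let $I_\eta(\varrho)$ be the stabilizer of the corresponding component over the concentric open disc of radius $\varrho$. For $\sigma\neq1$ put
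$$\varrho_\sigma(\eta)=\sup\{\varrho\le r\mid \sigma\notin I_\eta(\varrho)\},\qquad \cR(\xi)=\sup\{\varrho\le r\mid I_\eta(\varrho)=1\}.$$
Thus $\cR$ is the splitting radius, and $\cR<r$ if and only if $I_\eta\ne1$. The filtration $I_\eta(\varrho)$ is compatible with quotients of $G$.

Let $\psi$ be a coordinate on the disc upstairs. For $\sigma\in I_\eta\setminus\{1\}$ the function $\sigma\psi-\psi$ has no zero. So it is a constant, of absolute value $\delta_\sigma$, up to smaller terms. Weierstrass preparation gives
\begin{equation}\label{herbrand}
\varrho_\sigma=|dt/d\psi|\;\delta_\sigma\prod_{\tau\in I_\eta\setminus\{1\}}\max(1,\delta_\sigma/\delta_\tau).
\end{equation}

By simultaneous semistable reduction there is a finite tree $\Gamma$, ending in particular at the branch points, whose preimage is a skeleton of $Y$. The following facts are standard consequences of this and of \eqref{herbrand}; see \cite{ABBR}, \cite{T}.

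\begin{enumerate}
\item[(R1)] The groups $I_\eta(\varrho)$ are normal in $D_\eta$. Their successive quotients are elementary abelian and are centralized by $I_\eta$.
\item[(R2)] The groups $D$ and $I$ are constant along an open edge of the skeleton, and the $D/I$-torsor is Kummer there. At a point $\eta$ of type 2, the group $D_\eta/I_\eta$ is the Galois group of the \emph{residual covering} of $\IP^1_k$. The groups $D$ of the adjacent edges are the preimages of its inertia groups. Directions outside $\Gamma$ are unramified.
\item[(R3)] Each $\varrho_\sigma$ is continuous and piecewise monomial on the skeleton, with finitely many corners, all of type 2. On a disc attached to the skeleton at $\eta$ it equals $\min(r,\varrho_\sigma(\eta))$.
\item[(R4)] Let $\xi$ be of type 2 with $I_\eta=1$. Just above $\xi$, the filtration is the upper ramification filtration of the residual covering at $\infty$, and a break $b$ gives the radius $r\,(r/r(\xi))^{-b}$. Likewise, a torsor over $k((1/t))$ with highest break $b$ splits on the open disc of radius $|t_0|^{1-b}$ around any $t_0$ with $|t_0|>1$.
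\end{enumerate}

Over a base field the radii are computed over the completed algebraic closure. This does not change the wild inertia groups. The next lemma is a form of Dwork's transfer principle.

\begin{Lem}\label{dwork}
Let $X$ be affinoid and $h=a|f|^\alpha$, with $a>0$, $\alpha\in\mathbb Q$ and $f\in\cO(X)^\times$. If $\cR\ge h$ on the Shilov boundary, then the torsor splits on every open disc in $X$ with centre $z$ and radius at most $h(z)$, over any algebraically closed extension of $C$.
\end{Lem}

\begin{proof}
The Hasse derivatives $\partial^{[m]}$ in $t$ extend to $\cO(Y)$. For $g\in\cO(Y)$, Cauchy's estimate on generic discs gives $|\partial^{[m]}g|\,h^m\le\|g\|$ on the Shilov boundary, hence everywhere. The Taylor series at the points over $z$ thus converge and define the required sections.
\end{proof}

\begin{Cor}\label{convex}
\begin{enumerate}
\item A torsor on a closed disc with boundary point $\xi$, of type 2 or 3, splits on every open subdisc of radius $\cR(\xi)$.
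\item On an annulus, $\log\cR$ is a concave function of $\log r$.
\item At a point $v$ of type 2 with $\cR(v)<r(v)$, the slopes of $\log \cR$ in the directions leaving $v$ have sum at most $0$.
\item Suppose that a torsor on an annulus has trivial wild inertia at both ends. Then its monodromy group is the decomposition group at either end. This also holds over a subfield of $C$.
\end{enumerate}
\end{Cor}

\begin{proof}
For (1) take $h$ constant, and for (2) take $h=a|t|^\alpha$. Suppose that the sum in (3) is positive. Choose $h=a\prod|t-b_j|^{\alpha_j}$ with $h(v)=\cR(v)$, whose slopes are strictly smaller than those of $\cR$ in all directions of $\Gamma$. Then $h<\cR$ on the boundary of a small affinoid neighbourhood of $v$. Increasing $a$ slightly contradicts the lemma.

In (4) we have $\cR=r$ on the central segment, and all discs attached to it split. The residual coverings are tame coverings of $\Gm$, so they are totally ramified at $0$ and $\infty$. Thus each geometric component has one point over each end.
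\end{proof}

\section{Admissible chains and the main theorem}

\begin{Constr}\label{constr}
A \emph{state} $s$ consists of
\begin{itemize}
\item a frame $\rho$;
\item a flag $1=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=P(s)$ of $p$-subgroups, each normalized by $P(s)$ and $\rho(\Lambda)$;
\item a sign $+$ or $-$ for each \emph{layer} $F_i/F_{i-1}$.
\end{itemize}
Layers with smaller $i$ are called \emph{lower}. A state is \emph{initial} if $P(s)=1$ and $\rho(0,1)=1$.

Consider states $s_0$, $s_\infty$ and a possibly empty set of \emph{side states} $s_1,\dots,s_q$. Write $\rho_j$ and $P_j$ for their frames and groups. A layer is \emph{outgoing} if it has sign $+$ in $s_\infty$, or sign $-$ in one of the other states. Otherwise it is \emph{incoming}.

A \emph{junction} from $s_0$ to $s_\infty$ with these side states consists of
\begin{itemize}
\item a basis $(\lambda,\mu)$ of $\Lambda$ of determinant $1$;
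\item a subgroup $H\subset G$ containing all $P_j$ and all $\rho_j(\Lambda)$;
\item normal subgroups $1=B_0\subsetneq\dots\subsetneq B_m=B$ of $H$ which occur in the flag of every $s_j$, such that each $B_a/B_{a-1}$ is elementary abelian and centralized by $B$.
\end{itemize}
Put $d_0=\rho_0(\mu)$, $d_\infty=\rho_\infty(\mu)$, and $e_j=\rho_j(0,1)$ for $1\le j\le q$. We require the following.
\begin{enumerate}
\item[(J1)] The elements $\rho_0(\lambda)$, $\rho_\infty(\lambda)$ and $\rho_j(1,0)$, $1\le j\le q$, are all equal to one element $c$, which is central in $H/B$.
\item[(J2)] The normal closure $E$ in $H$ of $B$ and the $P_j,e_j$, $1\le j\le q$, lies in $\sn_G(B)$. Modulo the normal closure of $E,P_0,P_\infty$, we have $d_0=d_\infty$, and $H$ is generated by $c$ and $d_0$.
\item[(J3)] In each $s_j$, all layers above $B$ are outgoing. Between $B_{a-1}$ and $B_a$ there is a member $O_{j,a}$ of the flag such that, in this range, the layers below it are outgoing and those above it are incoming.
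\item[(J4)] For each $a$, either $B_a$ is generated by the $H$-conjugates of the $O_{j,a}$, $j\in\{0,\infty,1,\dots,q\}$, or $B_a\subset\sn_G(B_{a-1})$.
\end{enumerate}

Let $\leadsto$ be the smallest transitive relation on states with these two properties:
\begin{itemize}
\item $s\leadsto s'$ if $s$ and $s'$ are conjugate in $G$;
\item $s_0\leadsto s_\infty$ if there is a junction from $s_0$ to $s_\infty$ each of whose side states is reached by $\leadsto$ from an initial state.
\end{itemize}
\end{Constr}

\begin{Def}
An \emph{admissible chain} is a relation $s\leadsto s'$ together with $p$-subgroups $Q\supset P(s)$ and $Q'\supset P(s')$, normalized by the frames of $s$ and $s'$ respectively. We require that the conjugates of $Q$ and $Q'$ generate $p(G)$, and that both frames map onto $G/p(G)$.
\end{Def}

There are finitely many states and junctions, so $\leadsto$ is computed by a finite iteration. This proves the last assertion of Theorem \ref{main}.

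\begin{Ex}\label{ex}
Let $\ell\equiv1\bmod p$ be prime. Let $U\subset GL_4(\IF_\ell)$ be the unitriangular group, with elementary matrices $x_{ij}$. Put
$$P=\{\operatorname{diag}(1,1,\beta,1)\mid\beta^p=1\},\qquad P'=\{\operatorname{diag}(1,\alpha,1,1)\mid\alpha^p=1\}.$$
Let $G$ be the central product of $U\rtimes(P\times P')$ with a Heisenberg group $\gen{a,b}$ of order $\ell^3$, where $[a,b]=[x_{12},x_{24}]^{-1}$. Then $G/p(G)=(\IZ/\ell)^2$, and we have
\begin{align*}
(ax_{12},bx_{24};P,-)&\leadsto(ax_{12},bx_{24}x_{34};1)\\
&\leadsto(ax_{12}x_{13},bx_{34};1)\leadsto(ax_{13},bx_{34};P',+).
\end{align*}
The first step is a junction with $B=1$, $c=ax_{12}$ and $H=\gen{c,bx_{24},x_{34},P}$. The second is a conjugation by $x_{23}$. The third is a junction with $B=1$, $c=bx_{34}$ and $H=\gen{c,ax_{13},x_{12},P'}$. So $G$ is a quotient of $\pi_1(\cU)$. One end alone does not suffice. Indeed, a $p$-subgroup whose conjugates generate $p(G)$ is a Sylow subgroup, and its normalizer contains no frame mapping onto $G/p(G)$.

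Now let $G'\subset G$ be obtained by replacing $U$ with $\gen{x_{12},x_{24},x_{13},x_{34}}$. It contains the same two end states, but it is not a quotient of $\pi_1(\cU)$. To see this, note that the class of its central extension by $\gen{x_{14}}$ is a sum of three classes, coming from $\IF_\ell^2\rtimes P'$, from $\IF_\ell^2\rtimes P$ and from $G'/p(G')$. Given a connected torsor, pull them back to $H^2(X,\IZ/\ell)=\IZ/\ell$, where $X$ is the annulus of Lemma \ref{annulus}. Each can be computed from the frame at either end, and the third is not zero. By Corollary \ref{convex}(4), the wild inertia at some end maps onto $P'$. The frame there is trivial in $\IF_\ell^2\rtimes P'$, so the first class vanishes. So does the second. This is impossible, since the sum is zero.
\end{Ex}

We now prove the easier direction of the theorem. Let $K$ be a base field with value group $|x|^{\IZ[1/p]}$. Consider a $G$-torsor on an annulus or a disc over $K$ with coordinate $y$. Put $\kappa=1$ for an annulus and $\kappa=0$ for a disc. A point $|y|=r$ of type 3 then has a state, defined up to conjugacy. Its frame is that of Section 1, and its flag is the filtration (R1). A layer with radius $\varrho$ has sign $-$ if $\varrho/r^\kappa$ is strictly increasing in $r$ near the point, and sign $+$ otherwise.

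\begin{Lem}\label{necessary}
On an annulus, the state at the inner end leads to the state at the outer end. On a disc, an initial state leads to the state at the boundary.
\end{Lem}

\begin{proof}
We may assume that $\Gamma$ is spanned by the boundary and a finite Galois-stable set $\Sigma$ of algebraic points. We treat discs first, by induction on $|\Sigma|$, and then annuli. For a disc with $\Sigma\ne\emptyset$, move the origin to the average of a Galois orbit in $\Sigma$. This is possible because orbits have size prime to $p$, and it does not change the state at the boundary. Each geometric disc attached to the central segment now contains fewer points of $\Sigma$. Near the origin the state is initial.

The state is locally constant on the segment outside finitely many points of type 2. Let $v$ be one of them, with states $s_0$ just below and $s_\infty$ just above. We must show that $s_0\leadsto s_\infty$.

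Choose monomials $u=x^by^a$ and $w=x^\alpha y^\beta$ such that $|u(v)|=1$, $a>0$ is prime to $p$, $b,\alpha\in\IZ[1/p]$, and $\alpha a-\beta b=1$. Let $(\lambda,\mu)$ be the basis of $\Lambda$ dual to $(w,u)$. The other directions at $v$ are the sets $|u-u_j|<1$ with $u_j\in k^\times$. Each is an open disc over an extension of $K$ of degree $a$. On it we use the value of $w$ at the centre in place of $x$, and $u-u_j$ in place of $y$. Let $s_1,\dots,s_q$ be the states near $v$ of those discs which meet $\Gamma$. By induction they are reached from initial states.

Let $H$ be a decomposition group at $v$, with wild inertia $B$ and filtration $(B_i)$. Compute all the $s_j$ on branches at the chosen point over $v$. By (R3), the $B_i$ occur in every flag. The tame Galois group of $\cH(v)$ is the direct product of the absolute Galois group of $k(u)$ and the group acting on the roots of $w$. Hence, near $v$, the $H/B$-torsor is the product of a covering of the $u$-line over $k$ and a Kummer torsor of $w$ with central generator $c$. After conjugating the $s_j$ by elements of $B$, we get (J1).

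We shall use the following remark twice. Let $G_1$ be the monodromy group of a disc, $G_1'$ the geometric monodromy group, and $F$ a member of the flag near the boundary.
\begin{equation}\label{remark}
\text{If $G_1'$ lies in the normal closure of $F$ in $G_1$, then $G_1'\subset\sn(F)$.}
\end{equation}
Indeed, $G_1$ is generated by $G_1'$ and the frame, and the frame normalizes $F$.

\emph{Proof of \textup{(J2)}.} On the $j$-th side disc, divide the monodromy group by the normal closure of $B$. Then $\cR$ tends to the radius of the disc as we approach $v$. So the quotient torsor splits geometrically, by Corollary \ref{convex}(1). By \eqref{remark}, $P_j$ and $e_j$ lie in $\sn(B)$, which is normalized by $H$. Modulo the normal closure of $E,P_0,P_\infty$, the covering of the $u$-line is a tame covering of $\Gm$. This gives the second assertion.

\emph{Proof of \textup{(J3)} below $B$.} The radii of the layers between $B_{i-1}$ and $B_i$ have the same limit at $v$. So the lower layers have the smaller slopes when leaving $v$, and the outgoing layers come first.

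\emph{Proof of \textup{(J4)}.} Suppose that the conjugates of the $O_{j,i}$ generate a group $J\ne B_i$. Consider the $H/J$-torsor near $v$. It has $\cR(v)<r(v)$, and in each direction of $\Gamma$ its splitting radius is the radius of an incoming layer. The slope of $\log\cR$ when leaving $v$ is therefore greater than $\kappa$ upwards, at least $-\kappa$ downwards, and at least $0$ in all other directions. This contradicts Corollary \ref{convex}(3).

\emph{The layers above $B$.} Their radii are smaller than $r$ and tend to $r(v)$ at $v$. Hence they are outgoing in $s_0$ and in the side states, and also in $s_\infty$ if $\kappa=1$. In that case we are done.

Let $\kappa=0$. The layers of $s_\infty$ above $B$ have sign $+$ up to some member $F\supset B$ of the flag, and sign $-$ above $F$. Let $s_\infty'$ be obtained by changing these signs $-$ to $+$. We have found a junction from $s_0$ to $s'_\infty$. Take a disc slightly larger than that of $v$, and divide its monodromy group by the normal closure of $F$. At its boundary we then have $\cR>r(v)$. So the quotient torsor splits geometrically beyond $v$, and by (R2) on the whole disc. By \eqref{remark}, $P_\infty\subset\sn(F)$.

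This gives a junction from $s_\infty'$ to $s_\infty$ with no side states, whose group is $P_\infty\rho_\infty(\Lambda)$ and whose chain is the whole flag. An unchanged layer is outgoing in one of the two states, and a changed layer satisfies the second alternative of (J4).
\end{proof}

\begin{Prop}
In Theorem \ref{main}, \textup{(1)} implies \textup{(3)}.
\end{Prop}

\begin{proof}
Take the annulus of Lemma \ref{annulus}, and let $Q,Q'$ be wild inertia groups at its ends over $k((x))$. By Corollary \ref{convex}(4), their normal closure is $p(G)$ and both frames map onto $G/p(G)$. Extending scalars to $\widehat K_0$ preserves the tame quotients and replaces $Q,Q'$ by subgroups. Now apply Lemma \ref{necessary}.
\end{proof}

\section{Lifting and grafting}

\begin{Lem}\label{lift}
Let $V$ be a normal $p$-subgroup of $H$, and let an $H/V$-torsor be given on a domain $X$ over a base field.
\begin{enumerate}
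\item Suppose that $V$ is elementary abelian, and let $\cV$ be the associated locally constant sheaf on $X$. At each boundary point $\xi$, choose a lift $\tau_\xi$ to $H$ and a subsheaf $\cV_\xi\subset\cV|_\xi$. Assume that no proper locally constant subsheaf of $\cV$ contains all the $\cV_\xi$. Then there is a lift on $X$ which differs from each $\tau_\xi$ by a $\cV_\xi$-torsor.
\item For any $V$, lifts prescribed at all boundary points but one extend to a lift on $X$. We say that the remaining point is left \emph{free}.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (2) follows from (1) by induction on $|V|$. In (1) a lift exists, because $H^2(\Spec\cO(X),\cV)=0$ in characteristic $p$. It remains to show that $H^1(X,\cV)$ maps onto $\bigoplus_\xi H^1(\xi,\cV/\cV_\xi)$. These groups are cokernels of $\mathrm{Frob}-1$, whose image contains all small elements. So it suffices to prove that
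$$(\cV\otimes\cO)(X)+\bigoplus_\xi(\cV_\xi\otimes\cO)(\xi)\quad\text{is dense in}\quad\bigoplus_\xi(\cV\otimes\cO)(\xi).$$

Traces of \'etale coverings are surjective. We may thus extend the base field and replace $X$ by a connected covering $Z$ on which $\cV$ is constant. We may assume that $Z$ is the complement of disjoint open discs in a smooth projective curve, one for each boundary point. Runge's theorem (\cite{FM}, \cite{R}) says that the rational functions with poles in a given set are dense in the ring of an affinoid subdomain, if this set meets every component of the complement. Fix a boundary point $\eta$ of $Z$. Apply the theorem to thin annuli around the other boundary points, with poles at the centres of all the discs. We find that $\cO(Z)$ is dense in $\prod_{\eta'\ne\eta}\cH(\eta')$. The closure in question therefore contains $\cV_\eta\otimes\prod_{\eta'}\cH(\eta')$ for every $\eta$. Finally, the $\cV_\eta$ span $V$ by hypothesis.
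\end{proof}

A \emph{$G$-covering} is a $G$-torsor on the complement of a finite set in $\IP^1$, over $k$ unless we say otherwise. Let $d$ be a $p'$-element normalizing a $p$-group $P$. The covering has \emph{type $(P,d)$} at a point $b$ if its local torsor is a $P\gen d$-torsor which, modulo $P$, is the Kummer torsor of $t-b$ with generator $d$. At $\infty$ we use $t$ in place of $t-b$. The wild inertia group may be smaller than $P$. Types at boundary points of domains are defined in the same way.

\begin{Lem}\label{algebraize}
A torsor on a domain with rational holes extends to an algebraic torsor on $\IA^1_K$ minus the centres of the holes, with the same monodromy group. If $K$ is algebraically closed, there is a covering over $k$ with the same monodromy group and the same types.
\end{Lem}

\begin{proof}
At a boundary point $\xi$, the tame quotient is Kummer and extends to $\Gm$. Laurent polynomials are dense in $\cH(\xi)$. So the argument of Lemma \ref{lift} extends the local torsor to an algebraic torsor on $\Gm$ with the same group. Glue these extensions to the given torsor, normalize over the centres and $\infty$, and apply GAGA. For the last assertion, spread out over a $k$-variety and take a general fibre.
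\end{proof}

\begin{Def}
Let $P\lhd T$ be $p$-subgroups of $G$. We say that $P$ \emph{absorbs} $T$ if the following holds for every closed disc over every base field. Each $T/P$-torsor at the boundary point lifts to a $T$-torsor which extends to a $G$-torsor on the disc.
\end{Def}

If $P$ absorbs $T$, then it absorbs every group between $P$ and $T$. We call a hole of a domain \emph{filled} if a $G$-torsor is given on its closure, together with an $H$-torsor inducing it at the boundary point. All later lifts on the domain are required to agree with this $H$-torsor.

\begin{Lem}\label{hole}
Let $P\subset T$ be normal $p$-subgroups of $H\subset G$, and suppose that $P$ absorbs $T$. Let an $H/T$-torsor on a domain be given, with lifts to $H/P$ at all boundary points. These lifts extend after adding one filled hole.

Consequently, if $P\lhd T'$, $P$ absorbs $T$ and $T$ absorbs $T'$, then $P$ absorbs $T'$.
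\end{Lem}

\begin{proof}
Remove a small disc on which the torsor is trivial. Such a disc exists around a closed point with large enough residue field. Apply Lemma \ref{lift}(2), leaving the new boundary point free. There we obtain a $T/P$-torsor, so we can fill the hole.

For the second assertion, start with a $T'/P$-torsor at the boundary of a disc. Extend it first modulo $T$ and then modulo $P$, with two filled holes. Then lift to $T'$, leaving the outer boundary free.
\end{proof}

\begin{Lem}\label{graft}
\begin{enumerate}
\item In a covering, a point of type $(T,d)$ can be replaced by two points of types $(1,d)$ and $(T,1)$.
\item If $P\lhd T\gen d$ absorbs $T$, a point of type $(T,d)$ can be replaced by one of type $(P,d)$, without diminishing the monodromy group.
\item \textup{(Grafting.)} Let $B$ be a normal $p$-subgroup of $H\subset G$. Let $\cT$ be an $H/B$-covering of type $(1,e_i)$ at some finite points $b_i$, and let $\cT_i$ be $G$-coverings of type $(B,e_i)$ at $\infty$. Then there is a $G$-covering in which each $b_i$ is replaced by the finite branch points of $\cT_i$, with their types. At $\infty$ and at the other branch points of $\cT$, a type $(P/B,d)$ becomes $(P,d)$. Finite points of type $(T/B,1)$ can be removed if $B$ absorbs $T$.

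The new monodromy group contains a conjugate of that of each $\cT_i$. If $B=1$, $\cT$ is connected, and the $\cT_i$ are connected $G_i$-coverings of the stated types, we can obtain the monodromy group $\gen{H,G_1,G_2,\dots}$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Lemma \ref{algebraize} we may work with domains over an algebraically closed base field, obtained by removing small discs around the marked points.

For (2), attach an annulus carrying the Kummer $T\gen d/T$-torsor. Lift it modulo $P$ by Lemma \ref{hole}, with the given value at the old end and the Kummer torsor at the new end. Then lift to $T\gen d$, leaving the new end free. For (1), do the same with $P=1$ and leave the hole open.

For (3), put $\cT_i$ into the hole $|t-b_i|<\varepsilon$, using the coordinate $(t-b_i)/a^n$ with $|a|$ small. Fill the holes of type $(T/B,1)$ which are to be removed. Then lift $\cT$ to $H$, leaving the outer boundary free. If $B=1$ no lift is needed, and we glue along the given $\gen{e_i}$-torsors. The monodromy group is then given by van Kampen's theorem.
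\end{proof}

\section{Absorbing ramification}

This section is devoted to the proof of

\begin{Thm}\label{absorb}
Let $P$ be a $p$-subgroup of $G$ and let $M=\sn(P)$.
\begin{enumerate}
\item[(a)] $P$ absorbs every $p$-subgroup of $N_M(P)$ which contains it.
\item[(b)] Let $d\in N_G(P)$ and $d'\in dM$ be $p'$-elements. There is a connected $M\gen d$-covering of $\Gm$ of type $(1,d')$ at $0$ and of type $(P,d)$ at $\infty$.
\end{enumerate}
\end{Thm}

We use Raynaud's theorem \cite{R}: if $W=p(W)$, there is a connected $W$-covering of $\IA^1$. After a Kummer pull-back it has type $(S,1)$ at $\infty$, with $S$ a Sylow $p$-subgroup. We also use Riemann's existence theorem, in characteristic zero and for $p'$-groups over $k$.

We argue by induction, and assume from now on that the theorem holds for all groups of order less than $|G|$. We call $(R,e)$ a \emph{tail} if there is a $G$-covering of $\IA^1$ of type $(R,e)$ at $\infty$.

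\begin{Lem}\label{product}
Suppose that Theorem \ref{absorb} holds for $W$. Let $e_1,\dots,e_q,d$ be $p'$-elements with $d\equiv e_1\cdots e_q$ modulo $p(W)$. There is a $W$-covering of type $(1,e_i)$ at $q$ finite points and of type $(1,d)$ at $\infty$, whose other branch points have types $(T,1)$.
\end{Lem}

\begin{proof}
Let $S$ be a Sylow $p$-subgroup. By the Frattini argument and Schur--Zassenhaus, there is a $p'$-group $A\subset N_W(S)$ with $W=p(W)A$. Choose $a_i\in A$ congruent to $e_i$. Take a tame $A$-covering with generators $a_i$ at finite points and $a=a_1\cdots a_q$ at $\infty$. By (b) and Lemma \ref{graft}(1), there are coverings joining $(1,e_i)$ to $(1,a_i)$ with one extra point of type $(S,1)$. Using $t\mapsto1/t$, the same holds for $(1,a)$ and $(1,d)$. Graft these coverings together.
\end{proof}

The next lemma is our source of absorption.

\begin{Lem}\label{small}
Let $B$ be a normal $p$-subgroup of $H\subset G$. Consider an $H/B$-covering whose finite branch points have types $(1,e_i)$, where each $(B,e_i)$ is a tail. Let $D/B$ be an inertia group at $\infty$, and let $J\supset B$ be a normal $p$-subgroup of $D$. If the $D/J$-extension $L$ of $k((1/t))$ has highest break $b<1$, then $J$ absorbs every $T\subset D$ with $[T:J]=p$.
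\end{Lem}

\begin{proof}
Write $L^T=k((\pi))$, so that $L$ is given by $z^p-z=\pi^{-m}$ with $p\nmid m$. Write $t=\varphi(\pi)$, and put $\nu=[D:J]$. A $T/J$-torsor at the boundary point $\xi$ of a disc is given by $z^p-z=f$, with $f\in K[y^{\pm1}]$. Put $A=\max(1,|f|)$ and $\omega=\gamma y^N$. Here $N>0$ is so large that $y^Nf^j$ is a polynomial for all $j\le\nu$, and $\gamma\in K$ is so large that $|\omega|>A$.

Define $\pi_0\in\cH(\xi)$ by
$$\pi_0=\omega^{-p}\bigl(1-\omega^{-(p-1)m}+f\omega^{-pm}\bigr)^{-1/m}.$$
Then $\pi_0^{-m}=\omega^{pm}-\omega^m+f$. So the pull-back of $L$ by $t\mapsto\varphi(\pi_0)$ is the given torsor.

The element $\varphi(\pi_0)$ is $\omega^\nu$ times a unit of $k[[\omega^{-1},f/\omega]]$. Its terms $\omega^{\nu-i-j}f^j$ with $i+j<\nu$ add up to a polynomial $g(y)$ with dominant term of size $|\omega|^\nu$. The other terms have absolute value at most $A^\nu$. For large $\gamma$ we get
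$$|g-\varphi(\pi_0)|\le A^\nu<|g|^{1-b}.$$
By (R4), the pull-back of $L$ by $g$ is also the given torsor.

Now perform the construction of Lemma \ref{graft}(3) over $K$ on the disc $|t|\le|g|$, using the given tails. We get a $G$-torsor whose boundary value modulo $J$ is $L$. Its pull-back by $g$ is the required extension.
\end{proof}

Fix a Sylow $p$-subgroup $S$ of $G$. Recall that $P\subset S$ is \emph{strongly closed} if every element of $S$ which is conjugate to an element of $P$ lies in $P$. In this case we speak of \emph{$P$-elements} and \emph{$P$-subgroups} for those which are conjugate into $P$. The $P$-elements of any $p$-subgroup form a normal $P$-subgroup. So, by Sylow's theorem, the maximal $P$-subgroups of a subgroup $H$ are conjugate under the group $H^\circ$ generated by the $P$-elements of $H$. Let $\cP$ be the set of nontrivial $P$-subgroups.

Consider the following condition, which holds trivially for $P=S\neq 1$:
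\begin{equation*}\tag{$\star$}
\text{$P\ne1$ is strongly closed and absorbs no group $T\supsetneq P$.}
\end{equation*}
It implies that a $P$-subgroup $R$ absorbs no $T$ with $[T:R]=p$, unless $T$ is a $P$-subgroup. Indeed, we may assume $T\subset S$, and if $T\cap P=R$ then $P$ would absorb $TP$.

Let $N_0\lhd N_G(P)$ be generated by $P$ and all $e$ for which $(P,e)$ is a tail. The following construction is similar to those on the $p$-subgroup complex in \cite{Gr}.

\begin{Lem}\label{Phi}
Assume $(\star)$. There are principal homogeneous sets $\Phi(R)$ under $N_G(P)/N_0$, for $R\in\cP$, and isomorphisms $\Phi(R')\cong\Phi(R)$ for $R\subset R'$, which are transitive and $G$-equivariant, such that:
\begin{enumerate}
\item the sets $\Phi(P^g)$ are the fibres of $G/N_0\to G/N_G(P)$;
\item if $(R,e)$ is a tail, then $e$ acts trivially on $\Phi(R)$.
\end{enumerate}
In particular, the $P$-elements normalizing $R$ act trivially on $\Phi(R)$.
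\end{Lem}

\begin{proof}
The last assertion follows from (1), because $R$ and such an element lie in a common conjugate of $P$. We define $\Phi(R)$ by descending induction on $|R|$, starting with (1). Let $R$ be non-maximal, let $H=N_G(R)$, and let $U$ be a maximal $P$-subgroup of $H$. Then $U\supsetneq R$ and $H^\circ/R=\sn_{H/R}(U/R)$.

Theorem \ref{absorb} holds for $H/R$, and torsors lift from $H/R$ to $H$. Hence $U$ absorbs all $p$-subgroups of $N_{H^\circ}(U)$ containing it. By $(\star)$, $U$ is a Sylow subgroup of $H^\circ$. By (b) with $d'=1$, the pair $(U,e)$ is a tail for every $p'$-element $e\in N_{H^\circ}(U)$. Thus $N_{H^\circ}(U)$ acts trivially on $\Phi(U)$.

Define $\Phi(R)$ to be the set of $H^\circ$-invariant families $(\phi_U)$, where $\phi_U\in\Phi(U)$ and $U$ runs over the maximal $P$-subgroups of $H$. It maps isomorphically to each $\Phi(U)$.

We claim that $\phi_{U_1}$ and $\phi_{U_2}$ have the same image in $\Phi(V)$ whenever $R\subsetneq V\subset U_1\cap U_2$. We use descending induction on $|V|$, and may assume $U_1\ne U_2$. Then $V_i=N_{U_i}(V)$ is larger than $V$. There is $h\in N_H(V)^\circ$ such that $V_1^h$ and $V_2$ lie in a common $U_3$. By induction, $\phi_{U_1^h}$, $\phi_{U_3}$ and $\phi_{U_2}$ agree in $\Phi(V)$. Since $h$ acts trivially on $\Phi(V)$, the claim follows.

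For $R'\supsetneq R$ we now identify $\Phi(R)$ with $\Phi(R')$ through $\Phi(N_{R'}(R))$. By the claim this is well defined, transitive and equivariant.

Finally, let $(R,e)$ be a tail. By the Frattini argument there is a $p'$-element $e'\in eH^\circ$ normalizing $U$. By (b) for $H/R$ and grafting,
\begin{equation}\label{up}
\text{a type $(R,e)$ at $\infty$ can be replaced by the type $(U,e')$.}
\end{equation}
So $(U,e')$ is a tail. Hence $e'$, and therefore $e$, acts trivially on $\Phi(R)$.
\end{proof}

Consider a $G$-covering over a field $C$ as in Section 2. We call an edge of $\Gamma$ \emph{neutral} if its wild inertia group $I$ belongs to $\cP$ and its decomposition group acts trivially on $\Phi(I)$.

\begin{Lem}\label{neutral}
Assume $(\star)$.
\begin{enumerate}
\item Let $v$ be a vertex with $I_v\in\cP$ at which all edges but one are neutral. Let $D$ be the decomposition group of the remaining edge, and $J$ its subgroup of $P$-elements. If the $D/J$-extension given by the residual covering has all breaks less than $1$, then $D$ acts trivially on $\Phi(I_v)$. In particular, the edge is neutral if its wild inertia group belongs to $\cP$.
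\item Suppose that all wild inertia groups on and below an edge are $P$-subgroups. Suppose that they are nontrivial on the edge and on the paths to the branch points below it, and that these branch points have $p$-groups as inertia groups. Then the edge is neutral.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The action of $D_v/I_v$ on $\Phi(I_v)$ gives an \'etale covering of $\IA^1_k$ with all breaks less than $1$. It is trivial by the Riemann--Hurwitz formula.

(2) We use induction from the leaves. Let $v$ be the lower end of the edge. If $v$ is a branch point, then $D=I$. If $I_v=1$, there is no branch point below $v$. The residual covering is then \'etale over $\IA^1$ by Corollary \ref{convex}(1), and Lemma \ref{Phi}(2) applies. Otherwise we use (1).
\end{proof}

In characteristic zero we always choose the branch points, including $\infty$, with distinct reductions. Near a branch point whose inertia group is a nontrivial $p$-group, $\cR/r$ is a constant less than $1$. By concavity,
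\begin{equation}\label{leg}
\text{$I\ne1$ on the path from such a point to the Gauss point, inclusive.}
\end{equation}

\begin{Prop}\label{sylow}
Part \textup{(b)} of Theorem \ref{absorb}, without connectedness, holds for $P=S$.
\end{Prop}

\begin{proof}
We may assume that $S\ne1$ and $G=M\gen d$, where $M=p(G)$.

\emph{Step 1.} Let $e$ be a $p'$-element. Take a covering in characteristic zero with generator $e$ at $0$ and a nontrivial $p$-element at some other branch point. If $e\in M$, let all the other generators be nontrivial $p$-elements. By concavity and \eqref{leg}, the path from $0$ to the Gauss point is tame up to a vertex $v$ and wild afterwards. By Lemma \ref{dwork}, the residual covering $\cT_e$ at $v$ is \'etale over $\Gm$. It has type $(1,e)$ at $0$, and an inertia group $R\gen{f}$ at $\infty$ with wild part $R\ne1$.

If $e\in M$, then $f$ acts trivially on $\Phi(R)$. This is Lemma \ref{neutral}(2), in the coordinate $1/t$.

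\emph{Step 2: $N_M(S)\subset N_0$.} Let $e\in N_M(S)$ be a $p'$-element. Choose an $S\gen e$-covering $\cT'$ of $\Gm$, of type $(1,e)$ at $\infty$ and of type $(S,e)$ at $0$, which is wildly ramified at $0$. For instance, take a minimal $e$-stable subgroup $\IF_q$ of the centre of $S$ and an equation $z^q-z=t^{-m/n}$ for suitable $m$.

Over an algebraically closed base field, choose $\gamma$ with $|\gamma|<\varepsilon<1$. Glue $\cT'(t/\gamma)$ on $|t|\le\varepsilon$ to $\cT_e(t)$ on $|t|\ge\varepsilon$. By GAGA we get an algebraic covering of $\Gm$ with these local torsors at $0$ and $\infty$. It is defined over an algebraically closed subfield which contains $\gamma$ and has finite transcendence degree over $k$. So are the two local isomorphisms, since a finite separable extension of a Laurent series field remains a field when the algebraically closed field of constants is enlarged.

We now give this subfield a \emph{new} absolute value, with residue field $k$ and $|\gamma|>1$, and complete it. (Assign multiplicatively independent values to a transcendence basis.) By (R4), there are $b,b'>0$ such that $\cR/r=r^{-b}$ for large $r$, and $\cR/r=(r/|\gamma|)^{b'}$ for small $r$. Concavity gives
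$$\cR/r\le\min\bigl(r^{-b},(r/|\gamma|)^{b'}\bigr)<1\qquad\text{for all }r.$$
So the whole path from $0$ to $\infty$ is wild. The edges attached to it are neutral by Lemma \ref{neutral}(2), and the edge at $\infty$ is neutral by Step 1. By Lemma \ref{neutral}(1), the edge at $0$ is neutral. Thus $e$ acts trivially on $\Phi(S)$, that is, $e\in N_0$.

\emph{Step 3.} Apply \eqref{up} repeatedly to $\cT_{d'}$, until its type at $\infty$ is $(S,d'')$. Then $d''\in d'M=dM$. By Step 2, we have $d\equiv d''e_1\cdots e_q$ modulo $S$, where the $(S,e_i)$ are tails. Take a tame covering with these generators for the $p'$-group $N_G(S)/S$, and graft.
\end{proof}

\begin{Lem}\label{first}
Let $P$ be a strongly closed subgroup, possibly trivial, in any finite group. Consider a covering in characteristic zero whose generators at the finite branch points are $P$-elements or $p'$-elements. Suppose that the generator at $\infty$ is a $p$-element but not a $P$-element. Then there is a vertex $v$ with the following properties.
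\begin{enumerate}
\item All wild inertia groups at and below $v$ are $P$-subgroups.
\item Let $D$ be the decomposition group just above $v$, and $J$ its subgroup of $P$-elements. The $D/J$-extension given by the residual covering is wildly ramified, with all breaks less than $1$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\cR^*$ be the minimum of the $\varrho_\sigma$ over all $\sigma$ which are not $P$-elements. Call a point \emph{bad} if $\cR^*<r$. Subdivide $\Gamma$ so that $\cR^*$ is monomial on each edge. Call an edge \emph{rising} if it is bad and $\cR^*$ strictly increases upwards. The edge at $\infty$ is rising, and the edges at finite branch points are not bad. Let $v$ be the lower end of a rising edge with no rising edge below it.

Suppose that $v$ is bad. Near $v$, the function $\cR^*$ is the splitting radius of the quotient of the $D_v$-torsor by the $P$-elements of $I_v$. Its slopes leaving $v$ are nonnegative, and one is positive. This contradicts Corollary \ref{convex}(3). So $v$ is not bad. No point below $v$ is bad either, since $\cR^*$ would not increase between that point and $v$. This proves (1), and (2) follows from (R4).
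\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}\textup{(a)}]
We may assume $G=M$. Let $P$ be maximal among the counterexamples with $\sn(P)=G$, and let $P\subsetneq S$. Every larger $p$-subgroup satisfies (a).

If $P$ absorbed some $T\supsetneq P$, we could join $T$ to a Sylow subgroup of $N_G(P)$ by a subnormal chain. Lemma \ref{hole} would then give (a) for $P$. So $P$ absorbs no larger group.

\emph{Step 1: $P$ is strongly closed.} Suppose that it is not. We first find a subgroup $H$ and $p$-groups $R\subset D\subset H\cap N_S(P)$, such that $R$ is normal in $H$ and $P\cap R$ is not. We also find a connected $H/R$-torsor on any given disc minus filled holes, whose outer boundary value is a $D/R$-torsor. There are three cases.
\begin{itemize}
\item $P$ is not normal in $S$. Take $D=R=N_S(P)$, and $H\subset S$ containing $R$ with index $p$. Use the torsor $z^p-z=a/y$ with $|a|$ small. Its hole can be filled because $R$ absorbs $H$.
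\item $P\lhd S$, but some $p'$-element $e\in N_G(S)$ does not normalize $P$. Take $D=R=S$ and $H=S\gen e$. Use the Kummer torsor of $(y-a)/y$. Its two holes can be filled because $(S,e^{\pm1})$ are tails, by Proposition \ref{sylow}.
\item $P\lhd N_G(S)$. By Alperin's theorem \cite{Al}, conjugation between elements of $S$ is composed of conjugations by $N_G(S)$ and conjugations inside subgroups $R\subset S$ by $p$-elements of $N_G(R)$, where $N_S(R)$ is a Sylow subgroup of $N_G(R)$. So, for one such $R$, the group $H=p(N_G(R))$ does not normalize $P\cap R$. Take $D=N_S(R)$ and use Raynaud's theorem for $H/R$.
\end{itemize}

Let $P_0$ be the largest normal subgroup of $H$ in $P\cap R$. The nontrivial normal subgroup $(P\cap R)/P_0$ of $R/P_0$ contains a central element of order $p$. Let $V/P_0$ be generated by its $H$-conjugates. This group is elementary abelian and central in $R/P_0$, and $V\not\subset P$. Choose a subgroup $T/P\subset VP/P$ of order $p$ which is central in $DP/P$.

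Lift our torsor to $H$, leaving the outer boundary free, and let $\tau$ be the resulting $DP/P$-torsor there. Apply Lemma \ref{lift}(1) to $V/P_0$, with the subgroup $(V\cap P)/P_0$ at the outer boundary and the trivial subgroup at the holes. Then lift through $P_0$. We see that \emph{every} twist of $\tau$ by a $T/P$-torsor is, modulo $P$, the boundary value of a $G$-torsor on the disc.

Now let a $T/P$-torsor $\theta$ be given at the boundary of a disc. Remove a smaller disc $\Delta$ and construct $\tau$ for $\Delta$. The group $T$ absorbs $DP$. By Lemma \ref{hole}, after adding a filled hole, there is a $DP/T$-torsor which is trivial at the outer boundary and equals $\tau$ modulo $T$ at the boundary of $\Delta$. Lift it to $DP/P$ with outer value $\theta$, leaving the boundary of $\Delta$ free. There we get a twist of $\tau$, so we can fill $\Delta$. Finally, lift to $DP$, leaving the outer boundary free. Thus $P$ absorbs $T$, a contradiction. So $(\star)$ holds.

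\emph{Step 2: $N_0/P$ is a $p'$-group.} Otherwise, write a nontrivial $p$-element of $N_0/P$ as a product of elements $e_i$ such that the $(P,e_i)$ are tails. Apply Lemma \ref{first} to the corresponding $N_0/P$-covering and the trivial subgroup. Everything below $v$ is tame. By grafting the residual coverings, starting from the leaves, we see that $(P,e)$ is a tail for the generator $e$ of every edge below $v$. Lemma \ref{small}, with $B=J=P$, now contradicts $(\star)$.

Hence a $p$-element which normalizes $R\in\cP$ and is not a $P$-element acts nontrivially on $\Phi(R)$. Indeed, we may assume that it lies in $S$ together with $R$, and then $\Phi(R)\cong\Phi(P)=N_G(P)/N_0$.

\emph{Step 3.} Since $G=\sn(P)$, an element of $S\setminus P$ is a product of nontrivial $P$-elements. Apply Lemma \ref{first} to the corresponding $G$-covering. By \eqref{leg}, all paths between branch points are wild.

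If $I_v=1$, there is no branch point below $v$, and the residual covering is \'etale over $\IA^1$. Then Lemma \ref{small}, with $B=1$, contradicts $(\star)$. If $I_v\ne1$, the edges going down from $v$ are neutral by Lemma \ref{neutral}(2). By Lemma \ref{neutral}(1), $D$ acts trivially on $\Phi(I_v)$. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}\textup{(b)}]
We may assume that $P\ne1$ and $G=M\gen d$. We first ignore connectedness and use descending induction on $|P|$, starting from Proposition \ref{sylow}.

Let $H=N_G(P)$ have Sylow $p$-subgroup $P^+\supsetneq P$, and choose a $p'$-element $d^+\in d\,p(H)$ normalizing $P^+$. By induction there is a covering of $\Gm$ with types $(1,d')$ and $(P^+,d^+)$. By (a) and Lemma \ref{graft}(2), we may replace the second type by $(P,d^+)$. Lemma \ref{product} gives an $H/P$-covering of type $(1,d^+)$ at $0$ and $(1,d)$ at $\infty$. Graft the first covering onto it, and remove its other branch points by (a).

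For connectedness, start from Raynaud's $M$-covering of type $(S,1)$. Apply Lemma \ref{graft}(2) along a subnormal chain from $S$ down to $P$. This gives a connected $M$-covering of $\IA^1$ of type $(P,1)$. Graft it at $t=1$, and the covering found above at $t=0$, onto the Kummer $P\gen d/P$-covering.
\end{proof}

\section{Building a covering from a chain}

It remains to prove that (3) implies (2) in Theorem \ref{main}. We first realize each junction modulo its group $B$. We then arrange these pieces along a tree and lift them layer by layer, in an order dictated by the signs.

\begin{Prop}\label{residual}
For every junction there is an $H/B$-covering of type $(P_0/B,d_0)$ at $0$ and of type $(P_\infty/B,d_\infty)$ at $\infty$, whose monodromy group together with $c$ generates $H/B$. Its other branch points have types $(1,e_j)$, or $(T/B,1)$ with $T\subset E$.
\end{Prop}

\begin{proof}
We work in $W=H/B$ and keep the same letters for images. Put $M=\sn_W(P_0)$ and $M'=\sn_W(P_\infty)$, and let $N$ be the normal closure of $E,P_0,P_\infty$. By (J2) and Lemma \ref{join}, applied modulo $E$, we have $N=\gen{M,M'}E$. This remains true if $(P_\infty,d_\infty)$ is replaced by a conjugate.

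Let $N'/E$ be the nilpotent residual of $N/E$. Since $N/E$ is generated by $p$-elements, $N/N'$ is a $p$-group. The $p'$-elements $d_0$ and $d_\infty$ are congruent modulo $N$. By Schur--Zassenhaus we may assume, after conjugating $(P_\infty,d_\infty)$, that they are congruent modulo $N'$. Wielandt's theorem gives $N'\subset MM'E$. Hence $d_0m\equiv d_\infty m'$ modulo $E$, for some $m\in M$ and $m'\in M'$. Let $d'\in d_0M$ and $d''\in d_\infty M'$ be the $p'$-parts of these two elements. They are also congruent modulo $E$.

The group $E/p(E)$ is generated by conjugates of the $e_j$. So Lemma \ref{product} gives an $E\gen{d'}$-covering of type $(1,d')$ at $0$ and $(1,d'')$ at $\infty$, whose other branch points have the allowed types. We make it connected by grafting, at unbranched points, cyclic coverings unramified at $\infty$. For a $p$-element of $E$ we use a covering with one branch point. For a conjugate of $e_j$ we use the Kummer covering of a separable polynomial of degree $n$.

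Theorem \ref{absorb}(b) and the substitution $t\mapsto1/t$ give a connected $M\gen{d_0}$-covering joining $(P_0,d_0)$ to $(1,d')$. The theorem also gives a connected $M'\gen{d_\infty}$-covering joining $(1,d'')$ to $(P_\infty,d_\infty)$. Grafting the three coverings yields the monodromy group $N\gen{d_0}$.
\end{proof}

\begin{Prop}\label{realize}
If $s\leadsto s'$, there is a $G$-torsor on an annulus over $\widehat K_0$ with the following property. At the inner end it is a $P(s)\rho(\Lambda)$-torsor which modulo $P(s)$ is the Kummer torsor of the frame $\rho$ of $s$. The same holds at the outer end for $s'$.
\end{Prop}

\begin{proof}
\emph{Step 1: the pieces.} Cut an annulus into consecutive annuli, one for each junction in a derivation of $s\leadsto s'$. (If there is none, take the Kummer torsor.) Consider one junction $v$. Choose monomials $w=x^\alpha y^\beta$ and $u=x^by^a$, dual to $(\lambda,\mu)$ modulo $n$, with $\alpha a-\beta b=1$ and $a>0$ prime to $p$. We require that $|u|=1$ at an interior point of the annulus of $v$. This is possible because the ratios $b/a$ of the coprime pairs in a primitive class modulo $pn$ are dense in $\mathbb R$.

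Let the $u_i\in k^\times$ be the other branch points of the covering of Proposition \ref{residual}. Assign a side state $s_j$ to each point of type $(1,e_j)$. By grafting more Kummer coverings, or marking unbranched points, we arrange that every side state is assigned. Let $X_v$ be the annulus minus small discs $|u-u_i|<\varepsilon$. On $X_v$, multiply the pull-back of the covering under $u$ by the Kummer torsor of $w$ with the central generator $c$. This $H/B$-torsor is connected, because its decomposition group at $|u|=1$ is already $H/B$.

In a hole of type $(T/B,1)$, the boundary value is a $T\gen c/B$-torsor which extends to the hole modulo $T$. By (J2) and Theorem \ref{absorb}(a), $B$ absorbs $T$. By Lemma \ref{hole}, we may add this disc to $X_v$, apart from a filled hole.

A hole assigned to $s_j$ is a disc over a finite extension of the base field. We give it coordinates as in Lemma \ref{necessary}. Inside it we repeat the construction, for a derivation of $s_j$ from an initial state. On the central disc which remains, we put the Kummer torsor of the initial state; it involves only constants.

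Derivations are finite, so we obtain a finite tree of pieces. Two adjacent pieces meet in one point $\xi$ and assign conjugate states to it. We identify these states, and write $D_\xi=P\rho(\Lambda)$ for their group. Each layer at $\xi$ is outgoing for exactly one of the two pieces.

\emph{Step 2: the lifts.} At each $\xi$ we shall construct a $D_\xi$-torsor $\tau_\xi$, layer by layer from the top. We start with the Kummer torsor modulo $P$. The $H/B$-torsor on $X_v$ defines $\tau_\xi$ modulo $B$ at each boundary point of $X_v$. There is no conflict between neighbours, because the layers above $B$ are outgoing.

Operation $(v,a)$, for $a=m,\dots,1$, lifts the torsor on $X_v$ from $H/B_a$ to $H/B_{a-1}$. We perform it after $(v,a+1)$, and after the neighbours of $X_v$ have produced all incoming layers between $B_{a-1}$ and $B_a$. At that moment, $\tau_\xi$ is known modulo $O_{j,a}$ at each boundary point with state $s_j$. We need a lift which agrees with these torsors and with the filled holes. At the two ends of the original annulus we impose no condition.

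In the first case of (J4), Lemma \ref{lift}(1) provides the lift, with the subgroups $O_{j,a}/B_{a-1}$. Its hypothesis holds because $H$ acts on $B_a/B_{a-1}$ through $H/B$, and the $H/B$-torsor is connected. In the second case of (J4), $B_{a-1}$ absorbs $B_a$ by Theorem \ref{absorb}(a). Then Lemma \ref{hole} provides the lift, with one more filled hole. In both cases the lift defines $\tau_\xi$ modulo $B_{a-1}$, and so produces the outgoing layers.

\emph{Step 3: the order of the operations is not circular.} Consider a sequence of operations, each of which must directly precede the next. It moves from one piece to a neighbour through a layer which is outgoing for the first piece. We claim that if it leaves $X_v$ at $(v,a)$ and first returns at $(v,a')$, then $a'<a$. We use induction on the length of this excursion.

Since the pieces form a tree, the sequence leaves and returns through the same point $\xi$, by layers $L$ and $L'$. For the neighbouring piece, $L$ is incoming and $L'$ is outgoing. By induction, the index of the operations on that piece does not increase in between. So (J3), for that piece, shows that $L'$ is lower than $L$. For $X_v$, the layer $L$ is outgoing and the lower layer $L'$ is incoming. Now (J3) gives $a'<a$, as claimed.

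Thus there is no cycle, and all operations can be carried out. At the end, each $X_v$ carries an $H$-torsor with boundary values $\tau_\xi$. The induced $G$-torsors glue with one another, with the filled holes and with the central discs.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $s\leadsto s'$, $Q$, $Q'$ be an admissible chain, and take the torsor of Proposition \ref{realize}. Attach to its inner end an annulus carrying the Kummer $Q\rho(\Lambda)/Q$-torsor. Remove from this annulus a small disc on which the torsor is trivial. Fill the hole with a connected $\sn(Q)$-covering of $\IA^1$ of type $(Q,1)$, which exists by Theorem \ref{absorb}(b). Then lift to $Q\rho(\Lambda)$ by Lemma \ref{lift}(2), leaving the new end free. Do the same at the outer end, with $Q'$ and the frame $\rho'$ of $s'$.

The monodromy group now contains conjugates of $\sn(Q)\rho(\Lambda)$ and of $\sn(Q')\rho'(\Lambda)$. Both frames map onto $G/p(G)$. So the monodromy group contains $p(G)$ by Lemma \ref{join}, and it equals $G$. By Lemma \ref{algebraize} we obtain a connected $G$-torsor on $\Gm$ over $\widehat K_0$.

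Since $K_0$ is perfect, this torsor is defined over a smooth finitely generated $K_0$-subalgebra $A\subset\widehat K_0$. We may assume that the geometric components of the fibres form a finite \'etale $A$-scheme. As $K_0$ is henselian, $\Spec A$ has $K_0$-points arbitrarily close to the given $\widehat K_0$-point. By Krasner's lemma, the fibre at a close enough point is connected. This fibre is defined over a finite extension of $k((x))$, and every such extension is isomorphic to $k((x))$. This proves (2).
\end{proof}

\end{document}
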